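\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\subset}{\subseteq}

\def\E{\mathbb{E}}
\def\Z{\mathbb{Z}}
\def\HH{\mathbb{H}}
\def\II{\mathbb{I}}
\DeclareMathOperator{\supp}{supp}
\providecommand{\norm}[1]{\lVert#1\rVert}
\providecommand{\ip}[2]{\langle#1,#2\rangle}

\title[Almost-periods at logarithmic cost]{Almost-periods at logarithmic cost, and sets of small doubling in arbitrary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a finite subset of an arbitrary group with $|A^2| \leq K|A|$. We prove that $A$ is covered by $K^{O(\log K)}$ cosets of a subgroup that is nilpotent modulo a finite normal subgroup of size at most $K^{O(\log\log K)}|A|$. This is a quantitative form of the Breuillard--Green--Tao theorem. It implies a one-scale version of Gromov's theorem, and a Margulis lemma with constant $\exp(-O(n^2))$ under a lower bound on Ricci curvature.

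The main new tool is a non-abelian almost-periodicity theorem in which accuracy $\epsilon$ costs a factor of only $K^{O(\log(1/\epsilon) + \log\log K)}$. Every step of the argument but one loses a factor $K^{O(\log\log K)}$, and a loss of this order is unavoidable in the conclusion. The exception is a final use of the pigeonhole principle among matrices of dimension $O(\log K)$.
\end{abstract}

\maketitle

\tableofcontents

\parindent 0mm
\parskip 3mm

\section{Introduction and statements of results}
Freiman's theorem describes the finite sets of integers whose sumset is small. Croot and Sisask \cite{CS} devised their sampling method in order to have a substitute for Fourier analysis in arbitrary groups, and they pointed to non-abelian versions of Freiman's theorem as one of its natural uses. The qualitative problem was settled soon afterwards. Building on work of Hrushovski \cite{Hr}, and on almost-periodicity arguments from \cite{CS, Sa}, Breuillard, Green and Tao \cite{BGT} proved the Helfgott--Lindenstrauss conjecture: a set of doubling $K$ is covered by $O_K(1)$ cosets of a finite-by-nilpotent group whose finite part is not much larger than the set. Their proof gives no bound on the number of cosets. Bounds of the shape $\exp((\log K)^{O(1)})$ have recently been obtained by Gupta \cite{Gu} and announced by Jing and Tran \cite{JT}, and a polynomial bound is known to be false \cite{Eb}.

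Our aim is to prove the bound $\exp(O(\log^2 K))$. To do so we first prove an almost-periodicity theorem with a much better dependence on the accuracy than sampling provides.

\subsection{Notation}
Throughout, $G$ is a group, possibly infinite, and $\ell^2(G)$ is the real Hilbert space of square-summable functions on it. The group acts on this space by $(gf)(y) := f(g^{-1}y)$, and we identify $g$ with the corresponding orthogonal operator. We write $\norm{\cdot}$ both for the $\ell^2$ norm and for the operator norm. Commutators are $[g,h] := g^{-1}h^{-1}gh$, logarithms are natural, and $C$ is an absolute constant whose value may vary. All implied constants are absolute and effective.

\subsection{The almost-periodicity results}
The first result finds a function, with support not much larger than $A$, that a large part of $A$ translates to almost the same place.

\begin{proposition}[Almost-periods at logarithmic cost]\label{periods}
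Let $K \geq 3$ and $\epsilon \in (0,\frac12]$, and let $A \subset G$ be a finite non-empty set with $|A^2| \leq K|A|$. Put $L := C \log K \log(\epsilon^{-1}\log K)$. Then there are a set $A' \subset A$ and a non-negative unit vector $\phi \in \ell^2(G)$ such that
\[ |A'| \geq e^{-L}|A|, \qquad |\supp \phi| \leq e^{L}|A|, \]
and $\norm{a\phi - a'\phi} \leq \epsilon$ for all $a, a' \in A'$.
\end{proposition}

The arguments of \cite{CS, Sa} and their recent abelian refinements \cite{Fei, HKL} pay a power of $1/\epsilon$ in the exponent. In return for the improvement, we give up any claim that $\phi$ is supported on a bounded power of $A$.

The second result turns almost-periods into algebraic structure. For a finitely supported unit vector $\phi \geq 0$ and an even integer $q \geq 2$, put
\[ F_q(w) := \sum_{x \in G} \ip{x\phi}{w}^q, \qquad M(q) := \sup_{\norm{w}=1} F_q(w). \]
Roughly speaking, $M(q)$ counts the translates of $\phi$ that fit in a ball of radius $q^{-1/2}$. The parameter $\ell$ below is therefore a dimension.

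\begin{proposition}[Structure of almost-periods]\label{structure}
Let $\phi$ be as above, let $\ell \geq 1$, and let $q \geq 8000\ell$ be a multiple of $4$ with $M(q/2) \leq e^{\ell} M(q)$. Let $S \subset G$ be a finite non-empty set with $\norm{s\phi - s'\phi} \leq q^{-1/2}$ for all $s, s' \in S$. Then there are subgroups $H \lhd N \leq G$ with the following properties.
\begin{enumerate}
\item $|SH| \leq 2|\supp\phi|$.
\item $N/H$ has a central series with at most $C\ell^2 \log 2\ell$ factors, all cyclic.
\item There are a set $S' \subset S$ of size at least $q^{-C\ell}|S|$, an integer $r \leq 33\ell$, and a map $\rho$ from $S'$ to the real $r \times r$ matrices of norm at most $1$, such that
\[ \norm{\rho(s) - \rho(s')} \leq \tfrac{1}{20} \quad \Longrightarrow \quad sN = s'N. \]
\end{enumerate}
\end{proposition}

\subsection{Applications}

\subsubsection*{Sets of small doubling}
Together the two propositions give our main theorem.

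\begin{theorem}\label{main}
Let $K \geq 3$ and let $A \subset G$ be a finite non-empty set with $|A^2| \leq K|A|$. Then there are subgroups $H \lhd N \leq G$ such that
\begin{enumerate}
\item $A$ is covered by at most $K^{C\log K}$ right cosets of $N$;
\item $|H| \leq K^{C\log\log K}|A|$ and $|H \cap A^{-1}A| \geq K^{-C\log\log K}|H|$;
\item $N/H$ is nilpotent, of rank and step at most $C(\log K)^2\log\log K$.
\end{enumerate}
\end{theorem}

Here rank means the least number of generators. The theorem applies in particular to finite $K$-approximate groups. To our knowledge the exponent $2$ in the bound $\exp(O(\log^2 K))$ is new. For comparison, the outline in \cite{JT} uses a space of dimension $O(\log^3 K)$, and its first covering estimate is $\exp(O(\log^9 K))$. Conclusion (2) controls $H$ by its size, as in the polynomial Freiman--Ruzsa theorem \cite{GGMT}. Unlike \cite{BGT}, we do not place $H$ inside a bounded power of $A$.

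At least $K^{c\log\log K}$ cosets are sometimes needed in (1); see \S\ref{remarks}. We do not reach this bound, but we do reach it for the following reduction to matrices.

\begin{theorem}\label{reduction}
In Theorem \ref{main} one can also find a set $A'' \subset A$ of size at least $K^{-C\log\log K}|A|$, and a map $\rho$ from $A''$ to the real $r\times r$ matrices of norm at most $1$, where $r \leq C \log K$, such that $aN = a'N$ whenever $\norm{\rho(a)-\rho(a')} \leq \frac1{20}$.
\end{theorem}

\subsubsection*{Growth and the Margulis lemma}
The next two statements are known without explicit bounds: see \cite{BGT} for both, and Kapovitch and Wilking \cite{KW} for the Margulis lemma for fundamental groups.

\begin{corollary}\label{gromov}
Let $S$ be a finite symmetric generating set of $G$ that contains the identity, and let $K \geq 3$. If $|S^{2n}| \leq K|S^n|$ for some $n \geq K^{C\log K}$, then $G$ has a finite-by-nilpotent subgroup of index at most $K^{C \log K}$.
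\end{corollary}

\begin{corollary}\label{margulis}
Let $G$ act properly discontinuously by isometries on a complete Riemannian $n$-manifold with $\mathrm{Ric} \geq -(n-1)$, and let $x$ be a point. Then the group generated by the elements moving $x$ by at most $\exp(-Cn^2)$ has a finite-by-nilpotent subgroup of index at most $\exp(Cn^2)$.
\end{corollary}

We collect standard facts in \S\ref{prelims} and prove Proposition \ref{periods} in \S\ref{entropy}. The proof of Proposition \ref{structure} takes up \S\ref{orbits} and \S\ref{nilpotent}. The applications are deduced in \S\ref{deductions}, and \S\ref{remarks} discusses what is left open.

\subsection{Acknowledgements}
The proof draws on several earlier ideas. Minimising an entropy functional, and testing the minimiser against a sum and a conditioned variable, is the strategy of Gowers, Green, Manners and Tao \cite{GGMT}. Their fibring identity is abelian, and Lemma \ref{branching} takes its place here. Lemma \ref{doubling} is a variation on the good-tuples argument of \cite{CS}.

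The plan of \S\ref{nilpotent} follows the overview in \cite{JT}: one takes a vector that is a weighted mean of translates of $\phi$, projects onto the main eigenspaces of a covariance operator, and reads off a commutator inequality. What we add there is the choice of this vector as a maximiser of $F_q$, which gives linear bounds for the dimension and for the doubling exponent of its orbit. The shortest-element argument for nilpotence goes back to Bieberbach and Frobenius, and is also used in \cite{Gr, BGT}.

\section{Preliminaries on entropy and packing}\label{prelims}
All random variables in this section and the next take finitely many values. We write $\HH$ for Shannon entropy, $\II$ for mutual information and $D(\cdot\,\|\,\cdot)$ for relative entropy. We use the chain rule and the data processing inequality freely.

Let $X$ and $Y$ be $G$-valued, and not necessarily independent. Since $\HH(XY \mid X) = \HH(Y \mid X)$, we have $\HH(XY) - \HH(Y) = \II(X;XY) - \II(X;Y)$. Let $U$ be independent of $(X,Y)$. Applying this identity with $YU$ in place of $Y$, and then data processing, gives
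\begin{equation}\label{anchor}
-\II(X;Y) \leq \HH(XYU) - \HH(YU) \leq \II(X;XY).
\end{equation}

For probability distributions $p$ and $p'$, Jensen's inequality gives $D(p\,\|\,p') \geq -2\log\ip{\sqrt p}{\sqrt{p'}}$, and hence
\begin{equation}\label{hellinger}
\norm{\sqrt p - \sqrt{p'}}^2 \leq D(p\,\|\,p').
\end{equation}

We also need the usual volume bound.

\begin{lemma}\label{packing}
In a real normed space of dimension $n$, a subset of a ball of radius $R$ whose points are at mutual distances greater than $\delta$ has at most $(1+2R/\delta)^n$ elements. Consequently the ball is covered by this many closed balls of radius $\delta$.
\end{lemma}

\section{Proof of the almost-periodicity proposition}\label{entropy}
Fix $A$ with $|A^2| \leq K|A|$ and put $d := \log K \geq 1$. Let $U$ be uniform on $A$ and independent of all other variables.

By a \emph{pair} we mean two jointly distributed $G$-valued random variables $(X,Y)$. We define its \emph{size} and its \emph{cost} by
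\[ \sigma(X,Y) := \begin{cases} \II(X;XY) & \text{if $X$ and $Y$ are independent,}\\ 2\,\II(X;Y) + 2\,\II(X;XY) & \text{otherwise,}\end{cases} \]
\[ \kappa(X,Y) := \big(\HH(YU) - \log|A|\big) + \big(\HH(XYU) - \HH(X \mid Y)\big). \]
Both brackets in the cost are non-negative, and every pair satisfies
\[ \II(X;Y) + \II(X;XY) \leq \sigma(X,Y) \leq 2\,\II(X;Y) + 2\,\II(X;XY). \]
If $X$ and $Y$ are independent and uniform on $A$, then $\sigma \leq d$, and $\kappa \leq 3d$ by \eqref{anchor}. We call this the \emph{initial pair}.

Small size means that $X$ hardly moves the distribution of $Y$, and small cost keeps both variables comparable with $A$. The idea is to split any pair into two. The average cost stays almost the same, while the geometric mean of the sizes almost does not increase. The least possible cost should then be nearly concave as a function of $\log\sigma$, and so grow at most linearly in $\log(1/\sigma)$. This requires the sharp constants in the next lemma, and they are the reason for the two cases in the definition of $\sigma$.

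A \emph{random pair} is a pair chosen at random from a finite list.

\begin{lemma}[Splitting]\label{branching}
Let $(X,Y)$ have size $s$ and cost $\kappa$, and let $n \geq 4$ be even. Then there are $\theta \in [0,1]$ and random pairs $\Pi_+$, $\Pi_-$ such that
\begin{gather*}
\E\,\sigma(\Pi_+) \leq 4\theta\,(1+\tfrac4n)s, \qquad \E\,\sigma(\Pi_-) \leq (1-\theta)(1+\tfrac4n)s, \\
\tfrac12\E\,\kappa(\Pi_+) + \tfrac12\E\,\kappa(\Pi_-) \leq \kappa + ns.
\end{gather*}
\end{lemma}
\begin{proof}
\emph{Case 1: $X$ and $Y$ are independent.} Let $X'$ be a further independent copy of $X$. Put $W := X'X^{-1}$ and $i := \II(W;XY)$. Exchanging $X$ and $X'$ inverts $W$, so $\II(W;X'Y) = i$ as well. Thus $\Pi_+ := (W, XY)$ has size at most $4i$.

Let $\Pi_-$ be the pair $(X,Y)$ conditioned on a randomly sampled value of $W$. Its components are independent. Since $W$ and $XY$ are conditionally independent given $X$,
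\[ \E\,\sigma(\Pi_-) = \II(X;XY \mid W) = s - i. \]
We may therefore choose $\theta \in [0,1]$ with $i = \theta s$. The costs satisfy
\begin{align*}
\kappa(\Pi_+) &= 2\HH(XYU) - \log|A| - \HH(W) + i, \\
\E\,\kappa(\Pi_-) &\leq \HH(YU) + \HH(XYU) - \log|A| - \HH(X \mid W).
\end{align*}
Now $\HH(W) + \HH(X \mid W) = \HH(X,X') = 2\HH(X)$. By \eqref{anchor} the two costs thus sum to at most $2\kappa + 2s$.

\emph{Case 2: $X$ and $Y$ are not independent.} We shall take $\theta = \frac12$. Put $\Delta := ns/4$. Consider the distributions of tuples $(Y_0, X_1, \ldots, X_n)$ for which, writing $Y_j := X_jY_{j-1}$,
\begin{itemize}
\item $Y_0$ and $Y_n$ are each distributed as $Y$;
\item $X_j$ is distributed as $X$ for odd $j$, and as $X^{-1}$ for even $j$.
\end{itemize}
These form a compact convex set of measures on a finite set. One member is the Markov chain in which $(X_j, Y_{j-1})$ is distributed as $(X,Y)$ for odd $j$ and as $(X^{-1},XY)$ for even $j$. Its entropy is $\HH(Y) + n\HH(X) - \Delta$.

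From now on we use the unique member of maximal entropy. For this member the non-negative numbers
\[ \delta_j := \HH(X) - \HH(X_j \mid Y_0, X_1, \ldots, X_{j-1}) \]
sum to at most $\Delta$. Put $h_j := \HH(Y_j)$ and $W_j := X_{j+1}X_j$.

Maximality has two further consequences. First, reversing the tuple to $(Y_n, X_n^{-1}, \ldots, X_1^{-1})$ preserves both the constraints and the entropy, so $h_j = h_{n-j}$.

Second, $(X_j, X_{j+1})$ is conditionally independent of $Y_{j-1}$ given $W_j$. To see this, let $R$ consist of $Y_0$ and the remaining $X_i$. Resample $(X_j,X_{j+1})$ from its distribution given $W_j$, conditionally independently of $R$. This preserves the distributions of $(R,W_j)$ and of $(X_j,X_{j+1})$, and hence the constraints. It raises the entropy by $\II(X_j,X_{j+1};R \mid W_j)$, which must therefore vanish.

For an interval $J = \{k+1, \ldots, l\}$, write $X_J := (X_j)_{j \in J}$ and $\delta_J := \sum_{j\in J}\delta_j$. By the chain rule,
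\begin{equation}\label{block1}
\HH(X_J \mid Y_k) \geq |J|\,\HH(X) - \delta_J,
\end{equation}
and so $\II(X_J;Y_k) \leq \delta_J$. For $k \leq j \leq l$ we have $\HH(Y_j \mid X_J) = \HH(Y_k \mid X_J)$, whence
\begin{equation}\label{block2}
0 \leq \II(X_J;Y_j) \leq \delta_J + h_j - h_k.
\end{equation}
Taking $j = l = n$ gives
\begin{equation}\label{block3}
h_k - h_0 = h_k - h_n \leq \delta_{k+1} + \cdots + \delta_n.
\end{equation}
It follows from \eqref{block2} and \eqref{block3} that $\II(X_1,\ldots,X_k;Y_k) \leq \Delta$. So by \eqref{anchor},
\begin{equation}\label{block4}
\HH(Y_kU) \leq \HH(YU) + \Delta \qquad (0 \leq k \leq n).
\end{equation}

Choose $j$ uniformly from $\{1, \ldots, n-2\}$. Let $\Pi_+ := (W_j, Y_{j-1})$, and let $\Pi_-$ be $(X_j,Y_{j-1})$ conditioned on a randomly sampled value of $W_j$. By \eqref{block2},
\[ \sigma(W_j,Y_{j-1}) \leq 4(\delta_j + \delta_{j+1}) + 2(h_{j+1} - h_{j-1}). \]
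The right-hand sides are non-negative. As $h_n = h_0$ and $h_{n-1} = h_1$, their sum over $1 \leq j \leq n-1$ is at most $8\Delta = 2ns$.

The components of $\Pi_-$ are independent, so for fixed $j$ its expected size is
\[ \II(X_j;Y_j \mid W_j) \leq \II(X_j,X_{j+1};Y_j) \leq \delta_j + \delta_{j+1} + h_j - h_{j-1}. \]
By \eqref{block3} with $k = n-2$, these bounds sum over $1 \leq j \leq n-2$ to at most $2\Delta = ns/2$. Since $n/(n-2) \leq 1+4/n$, both claims about sizes follow.

Finally, for fixed $j$, \eqref{block4} bounds $\kappa(\Pi_+) + \E\,\kappa(\Pi_-)$ by
\[ 4\HH(YU) + 4\Delta - 2\log|A| - \HH(W_j \mid Y_{j-1}) - \HH(X_j \mid W_j, Y_{j-1}). \]
The last two entropies sum to $\HH(X_j,X_{j+1} \mid Y_{j-1})$, which is at least $2\HH(X) - \Delta$ by \eqref{block1}. Also $\HH(YU) - \HH(X) \leq \HH(XYU) - \HH(X\mid Y)$ by \eqref{anchor}. The two costs thus sum to at most $2\kappa + 5\Delta \leq 2\kappa + 2ns$.
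\end{proof}

To absorb the errors in this lemma we replace the logarithm by a slightly more concave function,
\[ f(x) := -\log(1 + x^{-1/2}) \qquad (x>0). \]
Since $f'(x) = 1/(2x(1+\sqrt x))$, this function is increasing and concave, and $xf'(x) \leq \frac12$. We claim that
\begin{equation}\label{gain}
\tfrac12 f(4\theta x) + \tfrac12 f((1-\theta)x) \leq f(x) - \tfrac1{200}\sqrt x \qquad (0 < x \leq 1,\ 0<\theta<1).
\end{equation}
Indeed, put $y := x^{-1/2}$, $y_1 := y/(2\sqrt\theta)$ and $y_2 := y/\sqrt{1-\theta}$. Then $y_1y_2 \geq y^2$, and H\"older's inequality gives $y_1 + y_2 \geq (1+2^{-2/3})^{3/2}y \geq 2.08y$. As $y \geq 1$,
\[ (1+y_1)(1+y_2) \geq (1+y)^2 + 0.08y \geq (1+y)^2(1 + 0.02\sqrt x), \]
and taking logarithms gives \eqref{gain}.

\begin{lemma}\label{descent}
For every $\eta \in (0,1]$ there is a pair of size at most $\eta$ and cost at most $Cd\log(2d/\eta)$.
\end{lemma}
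\begin{proof}
Put $\mu := 100d$ and $s_0 := \eta^{3/2}/(500\sqrt\mu)$. Consider the functional
\[ \Psi := \kappa + 10^7\mu\, f\big((\sigma + s_0)/\mu\big) \]
on pairs. It is bounded below by $10^7\mu f(s_0/\mu)$. Choose a pair at which $\Psi$ is within $\sqrt{\mu\eta}$ of its infimum and is no larger than at the initial pair. Let it have size $s$ and cost $\kappa$, and put $x := (s+s_0)/\mu$. Then
\[ \kappa + 10^7\mu f(x) \leq 3d + 10^7\mu f(\tfrac1{50}) < 10^7\mu f(\tfrac14) < 0. \]
Hence $x \leq \frac14$ and $\kappa \leq -10^7\mu f(s_0/\mu) \leq Cd\log(2d/\eta)$.

Suppose that $s > \eta$. Apply Lemma \ref{branching} with an even $n$ between $2000/\sqrt x$ and $2002/\sqrt x$. Define $x'$ and $\theta' \in (0,1)$ by
\[ \mu x' = (1+\tfrac4n)s + 2s_0, \qquad \theta'\mu x' = \theta(1+\tfrac4n)s + s_0. \]
Then $x \leq x' \leq 1$, and
\[ \E\,\sigma(\Pi_+) + s_0 \leq 4\theta'\mu x', \qquad \E\,\sigma(\Pi_-) + s_0 \leq (1-\theta')\mu x'. \]
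Moreover $f(x') - f(x) \leq \frac12\log(x'/x) \leq 2/n + s_0/(2\eta)$. By Jensen's inequality and \eqref{gain}, the quantity $\frac12\E\Psi(\Pi_+) + \frac12\E\Psi(\Pi_-)$ exceeds the value of $\Psi$ at our pair by at most
\[ 10^7\mu\left( \frac{ns}{10^7\mu} + \frac2n + \frac{s_0}{2\eta} - \frac{\sqrt x}{200} \right). \]
Each of the three positive terms is at most $\sqrt x/1000$. So some pair lowers $\Psi$ by at least $2\cdot10^4\mu\sqrt x > \sqrt{\mu\eta}$, contrary to our choice.
\end{proof}

\begin{proof}[Proof of Proposition \ref{periods}]
Take $\eta := (\epsilon/12)^2$. Let $(X,Y)$ be given by Lemma \ref{descent}, and let $L_0 \geq 1$ be the bound on its cost. Put $Z := XYU$, and let $p$ and $p'$ be the distributions of $YU$ and $Z$. If $p_x$ is the distribution of $YU$ given $X = x$, then
\[ \E\big( D(p_X\,\|\,p) + D(Xp_X\,\|\,p') \big) = \II(X;YU) + \II(X;Z) \leq \eta. \]
By \eqref{hellinger}, $\E\norm{X\sqrt p - \sqrt{p'}}^2 \leq 2\eta$. Call $x$ \emph{good} if $\norm{x\sqrt p - \sqrt{p'}} \leq 2\sqrt\eta$. Then $X$ is good with probability at least $\frac12$.

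The triples $(U,Y,Z)$ and $(U,Y,X)$ determine each other, so
\[ \HH(U \mid Y,Z) = \log|A| + \HH(X \mid Y) - \HH(Z \mid Y) \geq \log|A| - L_0. \]
Conditioning also on whether $X$ is good lowers this by at most $\log 2$, and no conditional entropy of $U$ exceeds $\log|A|$. Hence there are $y$ and $z$ with
\[ \HH(U \mid Y=y,\ Z=z,\ X \text{ good}) \geq \log|A| - 2L_0 - 2\log2. \]
Let $A' \subset A$ be the support of this conditional distribution, so that $|A'| \geq \frac14e^{-2L_0}|A|$. For $a \in A'$ the element $za^{-1}y^{-1}$ is good. With $\psi := z^{-1}\sqrt{p'}$, this says that $\norm{y^{-1}\sqrt p - a\psi} \leq 2\sqrt\eta$. Thus $\norm{a\psi - a'\psi} \leq 4\sqrt\eta$ for all $a,a' \in A'$.

It remains to truncate $\psi$. We have $p' \leq 1/|A|$ everywhere, and $\HH(Z) \leq \log|A| + 2L_0$ by \eqref{anchor}. Define $\tau>0$ by $4\tau^2 = e^{-4L_0}/|A|$. Markov's inequality, applied to the non-negative variable $-\log(|A|p'(Z))$, shows that at least half the mass of $\psi^2$ lies where $\psi \geq 2\tau$. So the function $\max(\psi-\tau,0)$ has norm at least $8^{-1/2}$, and its support has size at most $\tau^{-2} = 4e^{4L_0}|A|$. Let $\phi$ be its normalisation. Truncation is $1$-Lipschitz and commutes with translation, so $\norm{a\phi - a'\phi} \leq 12\sqrt\eta = \epsilon$.
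\end{proof}

\section{Extremal vectors and their orbits}\label{orbits}
In this section and the next, $\phi$, $q$ and $\ell$ are as in Proposition \ref{structure}. We write
\[ M := M(q), \qquad \beta := \sqrt{8\ell/q}, \]
so that $\beta^2 \leq 1/1000$. Since $\ip{x\phi}{w} = \sum_y \phi(y)w(xy)$, Minkowski's inequality and Cauchy--Schwarz give, for every even $q' \geq 2$,
\begin{equation}\label{young}
M(q') \leq M(2) \leq \norm{\phi}_1^2 \leq |\supp\phi|.
\end{equation}

\begin{lemma}
There is a non-negative unit vector $v$ with $F_q(v) = M$.
\end{lemma}
\begin{proof}
Take unit vectors $w_n$ with $F_q(w_n) \to M$. We have $F_q(w) \leq M(2)\sup_x|\ip{x\phi}{w}|^{q-2}$ for unit $w$, and $F_q$ is translation-invariant. We may therefore assume that $|\ip{\phi}{w_n}|$ is bounded away from zero, and that $w_n$ converges weakly to some $v \neq 0$.

The Br\'ezis--Lieb lemma \cite{BL} states that if a bounded sequence $f_n$ in $\ell^q$ converges pointwise to $f$, then $\norm{f_n}_q^q - \norm{f_n-f}_q^q \to \norm{f}_q^q$. Since $\norm{w_n - v}^2 \to 1 - \norm{v}^2$, it gives
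\[ M = F_q(v) + \lim_n F_q(w_n - v) \leq M\norm{v}^q + M(1-\norm v^2)^{q/2}. \]
As $q>2$, this forces $\norm v = 1$ and $F_q(v) = M$. Replacing $v$ by $|v|$ does not decrease $F_q$.
\end{proof}

Put $t_x := \ip{x\phi}{v} \in [0,1]$ and $\nabla(w) := M^{-1}\sum_x \ip{x\phi}{w}^{q-1}\,x\phi$. The Lagrange condition at $v$, together with translation-invariance, gives
\begin{equation}\label{lagrange}
\nabla(gv) = gv \qquad (g \in G).
\end{equation}
Let $\nu$ be the probability measure $\nu(x) := t_x^q/M$. On its support define $u_x := x\phi/t_x - v$. Then $u_x \perp v$ and $\norm{u_x}^2 = t_x^{-2}-1$. By hypothesis $\E_\nu\, t_x^{-q/2} = F_{q/2}(v)/M \leq e^\ell$. So \eqref{lagrange} and Jensen's inequality yield
\begin{equation}\label{moments}
\E_\nu\, u_x = 0, \qquad \E_\nu\norm{u_x}^2 \leq e^{4\ell/q}-1 \leq \beta^2.
\end{equation}
In particular some $x$ has $\norm{x\phi - v}^2 = 2(1-t_x) \leq t_x^{-2}-1 \leq \beta^2$. After translating $v$ we may and shall assume that
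\begin{equation}\label{close}
\norm{\phi - v} \leq \beta.
\end{equation}

By \eqref{moments}, the vector $v$ can be recovered from a random sample drawn from $\nu$. We use this to show that its orbit has dimension $O(\ell)$ at every small scale.

\begin{lemma}\label{doubling}
Let $0<\delta\leq3\beta$. The points of the orbit $Gv$ within distance $\delta$ of a given point of $Gv$ can be covered by $2e^{440\ell}$ closed balls of radius $\delta/2$ with centres in $Gv$.
\end{lemma}
\begin{proof}
We may take the given point to be $v$. Put $k := \lceil 64\beta^2/\delta^2\rceil$, so that $k\delta^2 \leq 73\beta^2$. Let $\mathcal G$ be the set of $k$-tuples $(x_i)$ from the support of $\nu$ such that
\[ \Big\lVert\sum_i u_{x_i}\Big\rVert^2 \leq 4k\beta^2 \quad\text{and}\quad \sum_i\norm{u_{x_i}}^2 \leq 4k\beta^2. \]
Then $\nu^k(\mathcal G) \geq \frac12$ by \eqref{moments} and Markov's inequality. The group acts on tuples diagonally.

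We first show that $g\mathcal G$ and $g'\mathcal G$ are disjoint if $h := gv - g'v$ has norm greater than $\delta/2$. Suppose that $(x_i)$ lies in both. The numbers $a_i := \ip{x_i\phi}{gv}$ and $a_i' := \ip{x_i\phi}{g'v}$ are positive, and the vector
\[ w := \frac1k\sum_i\Big(\frac1{a_i} - \frac1{a_i'}\Big)x_i\phi \]
lies within $4\beta/\sqrt k \leq \delta/2$ of $h$. But $\ip wh = \frac1k\sum_i(1/a_i - 1/a_i')(a_i-a_i') \leq 0$. So $\norm h \leq \delta/2$.

Next we show that $g\mathcal G$ has large measure if $\norm{gv-v} \leq \delta$. This time put $h := g^{-1}v - v$. For $(x_i) \in \mathcal G$ we have $\nu(gx_i) = \nu(x_i)(1+b_i)^q$, where
\[ b_i := \ip{v+u_{x_i}}{h} = -\tfrac12\norm h^2 + \ip{u_{x_i}}h. \]
The definition of $\mathcal G$ gives
\[ \Big|\sum_i b_i\Big| \leq \tfrac12k\delta^2 + 2\beta\delta\sqrt k \leq 54\beta^2, \qquad \sum_i b_i^2 \leq k\delta^2(\tfrac12\delta^2 + 8\beta^2) \leq \beta^2. \]
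As $\log(1+b) \geq b - b^2$ for $|b| \leq \frac12$, we get $\prod_i(1+b_i)^q \geq e^{-55q\beta^2} = e^{-440\ell}$. Hence $\nu^k(g\mathcal G) \geq \frac12e^{-440\ell}$.

It follows that at most $2e^{440\ell}$ orbit points within $\delta$ of $v$ can have mutual distances greater than $\delta/2$. A maximal such set provides the centres.
\end{proof}

\section{Obtaining a nilpotent group}\label{nilpotent}
We next find a tangent space to the orbit. The derivative of $\nabla$ at $w$ is the positive trace-class operator
\[ T_w := \frac{q-1}{M}\sum_x\ip{x\phi}w^{q-2}\,(x\phi)\otimes(x\phi), \]
which satisfies $T_{gw} = gT_wg^{-1}$. If $\norm w, \norm e \leq 1$, then H\"older's inequality and the definition of $M$ give
\[ \sum_x|\ip{x\phi}{w}|^{q-3}\,|\ip{x\phi}h|\,\ip{x\phi}e^2 \leq M\norm h. \]
Differentiating $\ip{T_we}{e}$ along a segment, we deduce that
\begin{equation}\label{lipschitz}
\norm{T_w - T_{w'}} \leq q^2\norm{w-w'} \qquad (\norm w,\norm{w'} \leq 1).
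\end{equation}

Write $T := T_v$. By \eqref{lagrange}, $Tv = (q-1)v$. The trace of $T$ is $(q-1)\E_\nu\, t_x^{-2}$, so by \eqref{moments} its eigenvalues on $v^\perp$ sum to at most $8\ell$. At most $32\ell$ of them are as large as $\frac14$. Hence there is an interval $(\theta_-,\theta_+) \subset [\frac14,\frac12]$ of length at least $1/(132\ell)$ that contains no eigenvalue.

Let $P$ be the orthogonal projection onto the sum of the eigenspaces with eigenvalue at least $\theta_+$, and let $P^\perp := 1-P$. Then $Pv = v$, and $P$ has rank $r \leq 33\ell$.

\begin{lemma}\label{tangent}
For every $g \in G$,
\[ \norm{P^\perp gP} \leq q^3\norm{gv-v} \quad\text{and}\quad \norm{P^\perp gv} \leq q^2\norm{gv-v}^2. \]
\end{lemma}
\begin{proof}
Put $h := gv-v$ and $B := P^\perp gP$. The operator $BT - TB = P^\perp(gT-Tg)P$ has norm at most $q^2\norm h$, by \eqref{lipschitz}. On the other hand, $\norm{BT} \geq \theta_+\norm B$ and $\norm{TB} \leq \theta_-\norm B$. So $\norm B \leq 132\ell q^2\norm h \leq q^3\norm h$.

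By \eqref{lagrange} we have $h = \int_0^1T_{v+\tau h}\,h\,\mathrm d\tau$, and so $\norm{h - Th} \leq \frac12q^2\norm h^2$. Since $0 \leq T \leq \frac12$ on the kernel of $P$, we also have $\norm{h - Th} \geq \frac12\norm{P^\perp h}$. Finally $P^\perp h = P^\perp gv$.
\end{proof}

Choose an integer $m$ with $2 \leq m \leq C\ell^2\log2\ell$ and
\begin{equation}\label{m}
2^m > (1+320m^3)^{r^2+r}.
\end{equation}
Put $\eta := 1/(80m^2)$ and $\Lambda := 4m^2q^3/\eta$. Define the \emph{length} and the \emph{coordinates} of $g \in G$ by
\[ \lambda(g) := \max\big(\norm{(g-1)P},\ \Lambda\norm{gv-v}\big), \qquad \xi(g) := \big(P(g-1)P,\ \Lambda P(gv-v)\big). \]
We have $\lambda(g^{-1}) = \lambda(g)$ and $\lambda(gh) \leq \lambda(g)+\lambda(h)$. The coordinates lie in a space of dimension $r^2+r$. We norm it by the larger of the norms of the two components, so that $\norm{\xi(g)} \leq \lambda(g)$.

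\begin{lemma}\label{gleason}
Let $g,h \in G$.
\begin{enumerate}
\item $\norm{\xi(gh)-\xi(g)-\xi(h)} \leq \lambda(g)\lambda(h)$.
\item If $\lambda(g) \leq 1$, then $\lambda(g) \leq 2\norm{\xi(g)}$.
\item If $\lambda(g),\lambda(h) \leq m$, then $\lambda(g^{-1}h) \leq \norm{\xi(g)-\xi(h)} + \eta/2$.
\item If $\lambda(g),\lambda(h) \leq \frac1{10}$, then $\lambda([g,h]) \leq 7\lambda(g)\lambda(h)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from the identity $(gh-1)-(g-1)-(h-1) = (g-1)(h-1)$, because $\norm{P(g-1)} = \norm{(g^{-1}-1)P} \leq \lambda(g)$.

By Lemma \ref{tangent}, the components that $\xi$ discards satisfy
\[ \norm{P^\perp gP} \leq q^3\lambda(g)/\Lambda, \qquad \Lambda\norm{P^\perp gv} \leq q^2\lambda(g)^2/\Lambda. \]
Both are at most $\lambda(g)/2$ when $\lambda(g) \leq 1$, which gives (2). Both are at most $\eta/4$ when $\lambda(g) \leq m$. This gives (3), since $\lambda(g^{-1}h) = \max(\norm{(h-g)P},\Lambda\norm{hv-gv})$.

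For (4), put $c := [g,h]$, so that $gh = (hg)c$ and $\lambda(c) \leq 1$. By (1) and (2),
\[ \tfrac12\lambda(c) \leq \norm{\xi(c)} \leq \norm{\xi(gh)-\xi(hg)} + \lambda(hg)\lambda(c) \leq 2\lambda(g)\lambda(h) + \tfrac15\lambda(c). \qedhere \]
\end{proof}

\begin{proof}[Proof of Proposition \ref{structure}]
Let $\mathcal B := \{g : \lambda(g) \leq \frac1{10}\}$, let $N$ be the group generated by $\mathcal B$, and let $H$ be the subgroup $\{g:\lambda(g)=0\}$. If $g \in \mathcal B$, then $\norm{g\phi-\phi}<1$ by \eqref{close}, so the supports of $g\phi$ and $\phi$ meet. Thus $\mathcal B$ is finite.

\emph{Part (1).} Fix $s_1 \in S$. Every $h \in H$ fixes $v$, so for $s \in S$ we have $\norm{sh\phi - s_1\phi} \leq 2\beta + q^{-1/2} \leq 1$. Hence $\ip{g\phi}{s_1\phi} \geq \frac12$ for all $g \in SH$. These inner products are non-negative for every $g \in G$, and they sum to $\norm\phi_1^2 \leq |\supp\phi|$.

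\emph{Part (2).} Put $N_0 := H$. As long as $N_{i-1} \neq N$, let $g_i$ be a shortest element of $\mathcal B\setminus N_{i-1}$, and let $N_i := \langle N_{i-1},g_i\rangle$. The process ends with $N_k = N$ for some $k$. The lengths $\lambda(g_i)$ are positive and non-decreasing, and every element shorter than $g_i$ lies in $N_{i-1}$.

By Lemma \ref{gleason}(4), for $g \in \mathcal B$ we have $[h,g] \in H$ for all $h \in H$, and $[g_i,g] \in N_{i-1}$. By induction each $N_i$ is normal in $N$, and $N_i/N_{i-1}$ is cyclic and central in $N/N_{i-1}$. It remains to bound $k$. Suppose for a contradiction that $k \geq 2m$.

We claim first that $\lambda(g_m) > \eta$. Suppose not. For $i \leq m$ let $w_i$ be the integer power of $2$ with $w_i \leq \lambda(g_i) < 2w_i$. The $2^m$ subset sums of the vectors $\xi(g_i)/w_i$ have norm at most $2m$. By Lemma \ref{packing} and \eqref{m}, two of them are within $\frac1{20}$ of each other. So there are $j \leq m$ and $e_i \in \{-1,0,1\}$, with $e_j = 1$, such that
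\[ \Big\lVert\sum_{i\leq j}e_i\,\xi(g_i)/w_i\Big\rVert \leq \tfrac1{20}. \]
The ratios $w_j/w_i$ are integers, so we may form
\[ g := g_j\prod_{i<j}g_i^{\,e_iw_j/w_i} \notin N_{j-1}. \]
This is a word in the letters $g_i^{\pm1}$, and the lengths of its letters sum to at most $2mw_j \leq 1$. Apply Lemma \ref{gleason}(1) once for each letter, and note that it also gives $\norm{\xi(g_i^{-1})+\xi(g_i)} \leq \lambda(g_i)^2$. We obtain
\[ \norm{\xi(g)} \leq \tfrac1{20}w_j + (2mw_j)^2 \leq \tfrac1{10}w_j. \]
Then $g$ is shorter than $g_j$ by Lemma \ref{gleason}(2), which is impossible. This proves the claim.

Every element of length at most $\eta$ therefore lies in $N_{m-1}$. Consider the $2^m$ products $g_m^{e_m}\cdots g_{2m-1}^{e_{2m-1}}$ with $e_i \in \{0,1\}$. They lie in distinct cosets of $N_{m-1}$, as one sees by reducing modulo $N_{i-1}$, where $i$ is the last index at which two exponent vectors differ. They all have length at most $m$. By Lemma \ref{packing} and \eqref{m}, two of them, $g$ and $h$, have $\norm{\xi(g)-\xi(h)} \leq \eta/2$. Lemma \ref{gleason}(3) then gives $\lambda(g^{-1}h) \leq \eta$, a contradiction. So $k<2m$.

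\emph{Part (3).} By \eqref{close}, the points $sv$ with $s \in S$ lie within $3\beta$ of $s_1v$. Since $\Lambda \leq q^C$, applying Lemma \ref{doubling} $O(\log q)$ times covers them by $q^{O(\ell)}$ balls of diameter at most $1/(20\Lambda)$. Let $S'$ consist of the $s \in S$ for which $sv$ lies in the most popular of these balls. Fix $s_0 \in S'$ and put $\rho(s) := Ps_0^{-1}sP$, regarded as an operator on the range of $P$.

For $s \in S'$ we have $\lambda(s_0^{-1}s) \leq 2 \leq m$. If $\norm{\rho(s)-\rho(s')} \leq \frac1{20}$, then $\norm{\xi(s_0^{-1}s)-\xi(s_0^{-1}s')} \leq \frac1{20}$. Lemma \ref{gleason}(3) now shows that $s^{-1}s' \in \mathcal B \subset N$.
\end{proof}

\section{Sets of small doubling}\label{deductions}

\begin{proof}[Proof of Theorems \ref{main} and \ref{reduction}]
By increasing $K$ and adjusting the constants, we may assume that $d := \log K$ is large. Apply Proposition \ref{periods} with $\epsilon := d^{-2}$ to obtain $A'$ and $\phi$, with $L = O(d\log d)$. For even $q \leq d^4$ and any $a \in A'$,
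\[ M(q) \geq F_q(a\phi) \geq |A'|(1-\epsilon^2/2)^q \geq \tfrac12e^{-L}|A|, \]
while $M(q) \leq e^L|A|$ by \eqref{young}. There are more than $1+\log d$ powers of $2$ between $d^2$ and $d^4$. One of them, $q$, therefore satisfies $M(q/2) \leq e^\ell M(q)$ with
\[ \ell := \max\Big(1,\ \frac{2L+1}{\log d}\Big) = O(d). \]
Since $d$ is large, $q \geq 8000\ell$. Also $\epsilon \leq q^{-1/2}$, so Proposition \ref{structure} applies with $S = A'$. Its second part gives Theorem \ref{main}(3). Its third part gives Theorem \ref{reduction}, with $A'' := S'$.

By its first part, $|A'H| \leq 2e^L|A|$. This bounds $|H|$. It also shows that $A'$ meets at most $2e^L|A|/|H|$ left cosets of $H$. One of these contains at least $\frac12e^{-2L}|H|$ elements of $A'$, so $|H\cap A^{-1}A| \geq \frac12e^{-2L}|H|$. This proves Theorem \ref{main}(2).

By Lemma \ref{packing}, the $r\times r$ matrices of norm at most $1$ are covered by $81^{r^2}$ sets of diameter at most $\frac1{20}$. Hence some left coset $aN$ contains a set $A_0 \subset A''$ with
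\[ |A_0| \geq 81^{-r^2}|A''| \geq e^{-O(d^2)}|A|. \]
If $b_1,\ldots,b_t \in A$ lie in distinct right cosets of $N$, then the sets $A_0b_i \subset aNb_i$ are disjoint subsets of $A^2$. So $t \leq K|A|/|A_0| \leq e^{O(d^2)}$, which is Theorem \ref{main}(1).
\end{proof}

Both corollaries rest on the following observation. Let $S$ be a symmetric generating set of a group, containing the identity. The number of right cosets of a given subgroup that meet $S^j$ increases strictly with $j$ until every coset has been met. So if $S^t$ meets at most $t$ right cosets, the subgroup has index at most $t$.

\begin{proof}[Proof of Corollary \ref{gromov}]
Apply Theorem \ref{main} to $A = S^n$. It is covered by $t \leq K^{C\log K} \leq n$ right cosets of $N$, and it contains $S^t$. So $N$ has index at most $t$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{margulis}]
Let $A$ be the finite set of elements moving $x$ by at most $1$. By the Bishop--Gromov inequality, the closed ball of radius $2$ about $x$ is covered by $e^{O(n)}$ balls of radius $\frac12$. At most $|A|$ elements send $x$ into any one of them, so $|A^2| \leq e^{O(n)}|A|$. By Theorem \ref{main}, $A$ is covered by $t \leq e^{O(n^2)}$ right cosets of a finite-by-nilpotent group $N$.

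Let $S$ be the set of elements moving $x$ by at most $\exp(-Cn^2) \leq 1/t$. Then $S^t \subset A$, so $N\cap\langle S\rangle$ has index at most $t$ in $\langle S\rangle$.
\end{proof}

\section{Further remarks}\label{remarks}

\subsection{A lower bound}
The following example appears in \cite{Gu}; see also \cite{Eb}. Let $G = \Z^n\rtimes S_n$ and $A = \{-R,\ldots,R\}^n\cdot S_n$, where $R \geq n!$. Then $|A^2| \leq K|A|$ with $K = 2^n$.

Suppose that fewer than $n!$ cosets of a finite-by-nilpotent group $N$ cover $A$. Then $N$ contains a non-zero translation along each coordinate axis. Taking iterated commutators with these translations shows that the permutation part of every element of $N$ is unipotent, and so trivial. But then $N \leq \Z^n$, and $A$ meets at least $n!$ cosets. Thus the bound in Theorem \ref{main}(1) cannot be lower than $K^{c\log\log K}$, for some absolute $c>0$.

\subsection{The remaining gap}
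We have not closed the gap between $K^{c\log\log K}$ and $K^{C\log K}$. It comes entirely from the factor $81^{r^2}$ in \S\ref{deductions}. This is the same volume count that gives the classical bound $\exp(O(r^2))$ in Jordan's theorem on finite linear groups. If the image of the map $\rho$ constructed in \S\ref{nilpotent} could be covered by $r^{O(r)}$ sets of diameter $\frac1{20}$, then the optimal bound $K^{O(\log\log K)}$ would follow from Theorem \ref{reduction}. The sharp forms of Jordan's theorem do not apply directly, because this image is only approximately and locally a group.

\end{document}
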